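\documentclass{amsart}
\usepackage{amssymb,enumerate,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\eps{\varepsilon}
\newcommand\db{\bar\partial}
\newcommand\Cone{\mathsf{C}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Sharp Hessian estimates on polarized K\"ahler manifolds]
{Period formulas and sharp $L^p$ Hessian estimates for harmonic functions
and heat semigroups on polarized K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

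\begin{abstract}
We prove that on noncollapsed polarized K\"ahler manifolds with bounded Ricci
curvature, harmonic functions and the heat semigroup satisfy $L^p$ Hessian
estimates for all $p<6$, with constants independent of the full curvature tensor
and of the injectivity radius. In complex dimension at least three, the
Calder\'on-Zygmund inequality holds uniformly on this class if $1<p<6$ and fails
if $p\ge6$. Earlier estimates stop at the exponent $4$, the codimension of the
set where curvature concentrates. The main tool is a formula which expresses the
Hessian energy of a holomorphic fibration through the periods of its vanishing
cycles.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete connected Riemannian manifold with Laplace-Beltrami
operator $\Delta$ and heat semigroup $P_t=e^{t\Delta/2}$. A lower bound on the
Ricci curvature is enough to control first derivatives of harmonic functions and
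of $P_tf$ \cite{CY,LY}. We study second derivatives under the assumptions
\begin{equation}\label{H}
|\Ric|\le K,\qquad \Vol B(x,1)\ge v>0\quad\text{for all }x\in M.
\end{equation}
These assumptions are natural for Einstein metrics. They allow arbitrarily large
curvature and arbitrarily small injectivity radius. We are interested in the
three estimates
\begin{align}
\Big(\fint_{B(x,r)}|\Hess u|^p\Big)^{1/p}
&\le C\Big(r^{-2}\sup_{B(x,2r)}|u|+\sup_{B(x,2r)}|\Delta u|\Big),
&&0<r\le1,\label{local}\\
\|\Hess P_tf\|_p&\le C\,(t\wedge1)^{-1}\|f\|_p,&&t>0,\label{semi}\\
\|\Hess u\|_p&\le C\big(\|\Delta u\|_p+\|u\|_p\big),
&&u\in C_c^\infty(M),\label{CZ}
\end{align}
where $C$ may depend only on the dimension, $K$, $v$ and $p$. The last one is
the Calder\'on-Zygmund inequality.

We first recall what is known. Bismut-type formulas \cite{Stroock,APT} give
pointwise Hessian bounds, and Chen, Cheng and Thalmaier \cite{CChT} obtained
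explicit local bounds of this kind for harmonic functions and for $P_tf$. Their
constants involve the curvature tensor $\Rm$ and $\nabla\Ric$. Inequality
\eqref{CZ} holds for $1<p\le2$ under a lower Ricci bound \cite{GP,CCT21}, but for
$p>2$ a lower curvature bound does not suffice \cite{HMRV}. For $p>2$ it is known
under any one of the following hypotheses: bounded Ricci curvature and a positive
injectivity radius \cite{GP}; a lower Ricci bound and Kato bounds on $|\Rm|^2$
and $|\nabla\Ric|^2$ \cite{CCT21}; bounded $\Rm$ \cite{HW}.

Under \eqref{H} alone, Cheeger and Naber \cite[Section 7]{CN15} proved
\eqref{local} for $p<4$, as a consequence of their solution of the codimension
four conjecture. The exponent $4$ is a barrier for arguments based on the size
of the curvature. An $L^m$ bound on $\Rm$ leads to an $L^{2m}$ bound on Hessians
\cite{Cheeger}, and the $L^2$ bound of Jiang and Naber \cite{JN} cannot be
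improved, as rescaled Eguchi-Hanson metrics show. This leaves two questions.
\begin{enumerate}[(i)]
\item \emph{Are Hessians of harmonic functions better than the curvature
suggests, so that \eqref{local} holds for some $p>4$?}
\item \emph{What is the exact range of $p$ in which \eqref{CZ} holds?}
\end{enumerate}

We answer both questions for \emph{polarized} K\"ahler manifolds, that is, those
whose K\"ahler form $\omega$ is the curvature form of a Hermitian holomorphic
line bundle. This is the setting of Donaldson and Sun \cite{DS}, except that $M$
need not be compact. It contains all complete K\"ahler-Einstein manifolds with
$\Ric=\pm g$, all Calabi-Yau metrics with $[\omega/2\pi]$ integral, and all
complete K\"ahler metrics with $\omega$ exact. Our main result is the following
(Theorems \ref{th-local}, \ref{th-semi}, \ref{th-CZ} and \ref{th-sharp}).
\begin{quote}
\emph{On complete polarized K\"ahler manifolds of complex dimension $n\ge3$
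satisfying \eqref{H}, the estimates \eqref{local}, \eqref{semi} and \eqref{CZ}
hold for all $1<p<6$. In every such dimension, and already for Ricci-flat
metrics, \eqref{CZ} fails for $p\ge6$, and \eqref{local} and \eqref{semi} fail
for $p>6$.}
\end{quote}
For instance, every K\"ahler-Einstein Fano manifold satisfies
\[
\|\Hess u\|_p\le C(n,p)\,\|\Delta u\|_p,\qquad 1<p<6.
\]
The proof also has a geometric consequence. At each single scale $s$, the set of
points of a unit ball at which $M$ is not close to a product with a flat factor
$\R^{2n-4}$ has volume $O(s^p)$ for all $p<6$ (Theorem \ref{th-split}). The
estimates of \cite{CN15} give this only for $p<4$. We do not know whether the
polarization, or the K\"ahler condition, can be dropped, nor whether
\eqref{local} and \eqref{semi} hold at $p=6$.

The gain from $4$ to $6$ has the following origin. Where curvature concentrates
in codimension four, $M$ is fibred by a holomorphic map $z$ to $\C^{n-2}$ whose
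fibres are small smoothings of $\C^2/\Gamma$. We show that the Hessian energy of
$z$ does not see the size of the curvature of the fibres. It sees only the
derivatives of the periods $\zeta$ of their vanishing cycles (Theorem
\ref{th-formula}). A cycle in a ball of radius $s$ has $|\zeta|\lesssim s^2$, and
$\zeta$ is holomorphic, so $|\partial\zeta|^2|\zeta|^{\epsilon-2}$ is integrable
for each $\epsilon>0$. Hence the region with harmonic radius about $s$ carries
Hessian energy $O(s^{4-2\epsilon})$, whereas the curvature estimates give about
$s^2$. Since $|\Hess z|\lesssim1/s$ there, the critical exponent becomes $6$.

Several ingredients come from earlier work. The fibration is constructed by the
peak section method of Tian \cite{Tian} and Donaldson-Sun \cite{DS}. On smooth
fibres, the computation behind Theorem \ref{th-formula} is a version with
boundary of the classical curvature computation for Hodge bundles
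\cite{Griffiths,Schumacher}. That periods govern ALE bubbles goes back to
Kronheimer \cite{Kronheimer}; see \cite{dBS,Tazoe} for degenerations of
surfaces. The covering argument adapts the quantitative stratification of
\cite{CN13}, and sharp maximal functions were applied to \eqref{CZ} in
\cite{CCT21}. The counterexample is the Calabi-Yau metric on $\C^3$ of
\cite{Li,CR,Sz}.

Section \ref{s2} constructs the fibration and proves the period formula. Section
\ref{s3} derives the local estimate. Section \ref{s4} treats the heat semigroup
and the Calder\'on-Zygmund inequality, and Section \ref{s5} shows that the range
is sharp.

\section{A period formula for the Hessian of holomorphic functions}\label{s2}

In Sections \ref{s2}--\ref{s4}, $M$ is a complete polarized K\"ahler manifold of
complex dimension $n\ge3$ satisfying \eqref{H}. We put $N=2n$ and $k=n-2$. The
constants in $\lesssim$ depend only on $n,K,v$ and on parameters already fixed.

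\subsection{Preliminaries}

For $r\le1$ we have $\Vol B(x,r)\asymp r^N$. We use the Harnack and Poincar\'e
inequalities, the segment inequality and cut-off functions of \cite{CC96}, the
Sobolev-Poincar\'e inequality
\begin{equation}\label{SP}
\Big(\fint_{B(x,r)}\Big|f-\fint_{B(x,r)}f\Big|^2\Big)^{1/2}
\lesssim r\Big(\fint_{B(x,r)}|\nabla f|^q\Big)^{1/q}
\end{equation}
with a fixed $q=q(n)\in(1,2)$, and the gradient estimate \cite{CTT}
\begin{equation}\label{grad}
\sup_{B(x,r)}|\nabla u|\lesssim r^{-1}\sup_{B(x,2r)}|u|+r\sup_{B(x,2r)}|\Delta u|.
\end{equation}

Let $r_h$ be the harmonic radius as defined in \cite{CN15}. It is a Lipschitz
function, and at the scale $r_h$ the metric has $W^{2,m}$ bounds in harmonic
coordinates for all $m<\infty$. We say that $(x,r)$ is \emph{$\delta$-close} to a
metric cone if $B(x,r/\delta)$ is within pointed Gromov-Hausdorff distance
$\delta r$ of the ball of the same radius about a vertex. If this holds for some
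cone, $(x,r)$ is called \emph{$\delta$-conical}. For a finite group
$\Gamma\subset U(2)$ acting freely on $S^3$, possibly trivial, let
$\Cone_\Gamma=\C^k\times\C^2/\Gamma$, with coordinates $w=(w',w'')$. We need the
following known facts.
\begin{enumerate}[(A)]
\item Under Gromov-Hausdorff convergence with the bounds \eqref{H}, volumes
converge and the regular set of the limit is open. On its compact subsets $r_h$
is bounded below, and the metrics and complex structures subconverge in
$C^{1,\alpha}$, the metrics also weakly in $W^{2,m}$. If $r\le\delta$ and $(x,r)$
is $\delta$-close to $\R^N$ with $\delta$ small, then $r_h(x)\ge4r$
\cite{Anderson,CC97}.
\item For $\kappa>0$ and $0<s\le r\le1$, by \cite[Section 1]{CN15},
\[
\Vol\big(B(x,r)\cap\{r_h\le s\}\big)\le C(\kappa)\,(s/r)^{4-\kappa}r^N.
\]
\item Given $\theta,\delta\in(0,1)$, $x\in M$ and $r\le1$, the number of integers
$l\ge0$ for which $(x,\theta^lr)$ is not $\delta$-conical is at most
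$C(\theta,\delta)$ \cite{CC96,CN13}.
\item Suppose that rescalings $r_i^{-2}\omega_i$ with $r_i\to0$ converge to a
metric cone. Its vertices form the maximal Euclidean factor $\R^j$ \cite{CN13}.
Either $j\le N-6$, or the cone is, with its complex structure, some
$\Cone_\Gamma$ with $|\Gamma|\lesssim1$. Indeed, the Euclidean factor is complex
\cite[Section 9]{CCT02}. If $j\ge N-4$, the cone is $\R^{N-4}$ times the cone
over a smooth Einstein $3$-manifold, by the codimension four theorem \cite{CN15}.
\end{enumerate}

\subsection{Construction of the fibration}

For a holomorphic map $z=(z_1,\dots,z_k)$ let $G_{bc}=(\nabla^{1,0}\bar z_b)(z_c)$,
with $\nabla^{1,0}$ normalized so that $G=I$ for $z=w'$ on $\Cone_\Gamma$. Suppose
that $|\nabla z|\lesssim1$ on $B(y,s)$. We call $B(y,s)$ a \emph{$\delta$-neck}
with group $\Gamma$ if there is a pointed $\delta s$-approximation from $B(y,s)$
to $B(0,s)\subset\Cone_\Gamma$ under which $z-z(y)$ is $\delta s$-close to $w'$.

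Let $a\le s/10$ and let $\delta$ be small in terms of $a/s$. By (A) and elliptic
regularity, for a suitable choice of the coordinates $w''$ the region
$\{|w|<s/2,\ |w''|>a/10\}$ of $\Cone_\Gamma$ embeds in $B(y,s)$, compatibly with
the approximation. At the scale $a$, the metric and the complex structure are
then $C^1$-close to the flat ones, and $z-z(y)$ is $C^2$-close to $w'$. In
particular $G$ is close to $I$ on this region, and also on average over
$B(y,3a)$. Put $\varrho=|w''|$ on the embedded region and $\varrho=0$ on the rest
of $B(y,4a)$. The \emph{tube} and its \emph{collar} are
\[
T(y,a)=\{x\in B(y,3a)\colon|z(x)-z(y)|<2a,\ \varrho(x)\le2a\},\qquad
\mathcal C=T(y,a)\cap\{\varrho\ge3a/2\}.
\]
The tube contains $B(y,a)$. The map $z$ from the tube onto its \emph{base}
$\{t\in\C^k\colon|t-z(y)|<2a\}$ is proper, and is a submersion where
$\varrho\ge a$.

The next lemma is the only place where the polarization is used.

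\begin{lemma}\label{lem-fib}
For every small $\delta'>0$ there is $\delta>0$ with the following property. Let
$r\le\delta$, let $(x_0,r)$ be $\delta$-close to some $\Cone_\Gamma$, and rescale
the metric so that $r=1$.
\begin{enumerate}[\rm(a)]
\item On $B(x_0,500)$ there are a smooth strictly plurisubharmonic function $F$
and a holomorphic map $z$ to $\C^k$ with $z(x_0)=0$ and $|\nabla z|\lesssim1$,
such that $B(x_0,500)$ is a $\delta'$-neck and
$\fint_{B(x_0,4)}\big(|\Hess z|^2+|G-I|\big)\le\delta'$.
\item For some integer $\nu\lesssim1$, the bundle $K_M^\nu$ has a nowhere
vanishing holomorphic section $\Theta$ on $B(x_0,50)$, and
$\psi=\nu^{-1}\log|\Theta|^2$ satisfies $|\psi|+|\nabla\psi|\lesssim1$ on
$B(x_0,12)$.
\end{enumerate}
The implied constants do not depend on $\delta'$.
\end{lemma}

\begin{proof}
Take a sequence $(M_i,r_i^{-2}\omega_i,x_i)\to\Cone_\Gamma$ with $r_i\to0$ and
polarizing bundles $L_i$. It suffices to construct the data for large $i$ along a
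subsequence. Let $\nu=|\Gamma|$ and choose multiples $l_i$ of $\nu$ with
$l_ir_i^2\to1$. We may work with the metrics $l_i\omega_i$.

On the regular part of $\Cone_\Gamma$ the connections of $L_i^{l_i/\nu}$
subconverge modulo gauge. The limit differs from the standard connection of the
same curvature by a character of $\Gamma$. Hence $L_i^{l_i}$ converges to the
trivial bundle with metric $e^{-|w|^2/2}$. Consider its sections
$1,w'_1,\dots,w'_k$, and the $\Gamma$-invariant section
$(dw_1\wedge\dots\wedge dw_n)^\nu$ of its tensor product with $K^\nu$. Cut these
sections off near infinity and near the singular set, which has codimension four,
and transplant them to $M_i$. If the cut-offs tend to $1$ slowly enough, then
$\db$ of the transplanted sections tends to $0$ in $L^2$ and locally uniformly on
the regular part.

The rescaled Ricci curvature tends to zero, so H\"ormander's estimate holds with
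a uniform constant on the complete manifold $M_i$ \cite{Demailly}. We obtain
holomorphic sections $s_0,\dots,s_k$ of $L_i^{l_i}$ and $s_*$ of
$L_i^{l_i}\otimes K_{M_i}^\nu$. They are bounded in $L^2$ and converge to the
model sections locally uniformly on the regular part. Moser iteration, as in
\cite[Proposition 2.1]{DS}, bounds $|s_*|$, $|s_j|$ and $|\nabla s_j|$
uniformly. Thus $|s_0|^2\to e^{-|w|^2/2}$ uniformly on bounded sets. Put
\[
F=-\log|s_0|^2,\qquad z_b=s_b/s_0-(s_b/s_0)(x_i),\qquad\Theta=s_*/s_0 .
\]
Then $i\partial\db F=l_i\omega_i$, the maps $z$ are uniformly Lipschitz and
converge uniformly to $w'$ on bounded sets, and $G\to I$ in $L^1$. Bochner's
formula with a cut-off function gives $\Hess z\to0$ in $L^2$. This proves (a).

For large $i$, $\Theta$ has no zero on the collar of $T(x_i,50)$. If it vanished
at a point of this tube, its zero set would meet the fibre of $z$ through that
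point in a compact analytic set of dimension at least $n-k-1=1$. This is
impossible because $F$ is strictly plurisubharmonic. So $\Delta\psi$ is a
constant multiple of the scalar curvature. Moreover $\psi$ is bounded above, and
it is bounded near any fixed regular point. The Harnack inequality and
\eqref{grad} give (b).
\end{proof}

\subsection{Periods of vanishing cycles}

For the rest of this section we are in the situation of Lemma \ref{lem-fib}, and
$T_0=T(x_0,4)$. On the unramified $\nu$-fold cover of $T_0$ defined by
$\Omega^\nu=\Theta$ there is a nowhere vanishing holomorphic $n$-form $\Omega$.
Let $\Sigma\subset\{|t|<8\}$ be the set of critical values of $z|_{T_0}$. It is a
proper analytic subset, by the theorems of Remmert and Sard.

Let $T=T(y,a)\subset T_0$ be a tube, possibly $T_0$ itself. For $t\notin\Sigma$
in its base, let $Y_t(T)$ be the preimage in the cover of the fibre
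$T\cap z^{-1}(t)$. It carries the holomorphic $2$-form $\Omega_t$ defined by
$\Omega=dz_1\wedge\dots\wedge dz_k\wedge\Omega_t$. Let $m$ be the measure
$dt\,\Omega_t\wedge\bar\Omega_t$ on the cover, where $dt$ is Lebesgue measure. It
is a constant multiple of $e^\psi\,d\!\Vol$. Functions and vector fields are
lifted to the cover whenever they are integrated against $m$ or over $Y_t$.

Let $R_t(T)$ be the set of \emph{roots}, that is, of classes
$\alpha\in H_2(Y_t(T);\mathbb Z)$ with $\alpha\cdot\alpha=-2$. Put
$\zeta_\alpha(t)=\int_\alpha\Omega_t$. Away from $\Sigma$ the fibres form a
smooth bundle, and the $\zeta_\alpha$ are locally defined holomorphic functions,
permuted by the monodromy.

\begin{lemma}\label{lem-lattice}
The intersection form on $H_2(Y_t(T);\mathbb Z)$ is a negative definite root
lattice of rank $\lesssim1$. In particular, inclusion identifies $R_t(T)$ with a
subset of $R_t(T_0)$, and $\#R_t(T_0)\lesssim1$.
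\end{lemma}

\begin{proof}
A component $Y$ of $Y_t(T)$ is a compact complex surface with strictly
pseudoconvex boundary, on which $F$ is strictly plurisubharmonic. So
$\partial Y\ne\emptyset$ and $Y$ is a Stein domain \cite{Grauert}. In particular
$\partial Y$ is connected and $Y$ is a minimal symplectic filling.

By Gray's stability theorem, $\partial Y$ is $S^3/\Gamma'$ with its standard
contact structure, where $\Gamma'$ is a subgroup of the group of the neck. The
form $\Omega_t$ trivializes the canonical bundle. Hence the flat line bundle on
$S^3/\Gamma'$ given by the character $\det$ is topologically trivial, which
forces $\Gamma'\subset SU(2)$.

By the theorem of Ohta and Ono \cite{OO}, a minimal symplectic filling of the
link of a simple singularity is diffeomorphic to its Milnor fibre. For trivial
$\Gamma'$ it is a ball \cite{McDuff}. The intersection form of the Milnor fibre is
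the negative definite root lattice of type $A$, $D$ or $E$ associated with
$\Gamma'$. There are at most $\nu$ components, and $|\Gamma'|\lesssim1$.
\end{proof}

Fix a function $\chi_2$ of $\varrho$, with values in $[0,1]$, equal to $1$ for
$\varrho\le3a/2$ and to $0$ near $\varrho=2a$. We take its first and second
derivatives to be $O(a^{-1})$ and $O(a^{-2})$. Write $Y_t=Y_t(T)$, and let
$\mathcal C_t\subset Y_t$ be the part lying over the collar. Since $\partial Y_t$
is a union of rational homology spheres, the intersection form is defined on
$H^2(Y_t;\C)$.

\begin{lemma}\label{lem-period}
For every closed complex $2$-form $\xi$ on $Y_t$,
\begin{equation}\label{coh}
\int_{Y_t}\chi_2\,\xi\wedge\bar\xi=-\|[\xi]\|^2+O\Big(\int_{\mathcal C_t}|\xi|^2\Big),
\qquad
\|[\xi]\|^2:=-[\xi]\cdot[\bar\xi]\asymp\sum_{\alpha\in R_t(T)}\Big|\int_\alpha\xi\Big|^2 .
\end{equation}
Moreover
\begin{equation}\label{size}
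\int_{Y_t}\chi_2\,\Omega_t\wedge\bar\Omega_t\lesssim a^4,\qquad
|\zeta_\alpha(t)|\lesssim a^2\quad\text{for }\alpha\in R_t(T),
\end{equation}
and for all $\kappa\in(0,1)$ and $\lambda>0$,
\begin{equation}\label{area}
\int_{|t|<4}\ \sum_{\alpha\in R_t(T_0),\ |\zeta_\alpha(t)|\le\lambda^2}
|\partial\zeta_\alpha|^2\,dt\le C(\kappa)\,\lambda^{4-\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
The components of $\mathcal C_t$ are uniformly bi-Lipschitz to standard annuli of
size $a$, and they have no cohomology in degree two over $\C$. Thus $\xi=d\beta$
on $\mathcal C_t$ with $\|\beta\|_{L^2}\lesssim a\|\xi\|_{L^2(\mathcal C_t)}$. The
form
\[
\xi_c=\xi-d((1-\chi_2)\beta)=\chi_2\xi+d\chi_2\wedge\beta
\]
is closed and vanishes near $\partial Y_t$, so
$[\xi]\cdot[\bar\xi]=\int\xi_c\wedge\bar\xi_c$. Together with Lemma
\ref{lem-lattice} this gives \eqref{coh}.

Take $\xi=\Omega_t$. Then $\Omega_t\wedge\bar\Omega_t$ is a positive volume form,
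$\|[\Omega_t]\|^2\ge0$, and $|\Omega_t|\lesssim1$ on the collar. So \eqref{coh}
implies \eqref{size}.

The function $\Phi=\sum_{\alpha\in R_t(T_0)}|\zeta_\alpha|^{\kappa/2}$ is single
valued, bounded and subharmonic on $\{|t|<8\}\setminus\Sigma$. Since $\Sigma$ is
polar, $\Phi$ extends subharmonically, and its Riesz mass in $\{|t|<4\}$ is
$\lesssim1$. Where $\zeta_\alpha\ne0$, the Laplacian of
$|\zeta_\alpha|^{\kappa/2}$ is a fixed positive multiple of
$\kappa^2|\zeta_\alpha|^{\kappa/2-2}|\partial\zeta_\alpha|^2$. On the zero set of
$\zeta_\alpha$ we have $\partial\zeta_\alpha=0$ almost everywhere. This proves
\eqref{area}.
\end{proof}

\subsection{The period formula}

Let $\bar G$ be the average of $G$ over $B(y,3a)$, and define vector fields of
type $(1,0)$ by
\[
Z_b=\sum_c(\bar G^{-1})_{bc}\nabla^{1,0}\bar z_c,\qquad
X_b=\sum_c(G^{-1})_{bc}\nabla^{1,0}\bar z_c,\qquad E_b=X_b-Z_b .
\]
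The field $Z_b$ is smooth. The field $X_b$ is defined off the critical set of $z$
and lifts $\partial/\partial t_b$, that is, $X_bz_c=\delta_{bc}$. For
$t\notin\Sigma$ the Lie derivative of $\Omega_t$ along $X_b$ is a closed
$2$-form $\xi_b$ on $Y_t$, and
\begin{equation}\label{GM}
\int_\alpha\xi_b=\partial\zeta_\alpha/\partial t_b .
\end{equation}

Let $\chi_1$ be a real test function on the base and put $\chi=\chi_1(z)\chi_2$.
We write $\dv$ for the divergence with respect to $m$, and
$\chi_{U\bar V}=U^i\,\overline{V^j}\,\partial_i\partial_{\bar j}\chi$. The
derivative $\nabla_{\bar V}U=\db U(\bar V)$ does not depend on the metric. Since
$X_bz_c$ is constant, $\nabla_{\bar V}X_b$ is tangent to the fibres, and so
$(\nabla_{\bar V}X_b)\chi$ is supported in the collar. Off the collar $\chi$ is a
function of $z$, and $X_b$ enters the expressions below only through $X_bz_c$.
Thus the integrands in the last line of \eqref{formula} extend smoothly across
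the critical set.

\begin{theorem}\label{th-formula}
With the notation above,
\begin{align}\label{formula}
\sum_b\int\chi\,|\db Z_b|^2\,dm
&=-\sum_b\int\chi_1(t)\Big(\int_{Y_t}\chi_2\,\xi_b\wedge\bar\xi_b\Big)dt
+\sum_b\int\chi\,|\dv Z_b|^2\,dm\\
&\quad+\sum_b\int\Big(\chi_{E_b\bar E_b}+2\re(\nabla_{\bar E_b}X_b)\chi
-2\re E_b\chi\,\overline{\dv Z_b}\Big)dm .\notag
\end{align}
\end{theorem}

\begin{proof}
In holomorphic coordinates with $\Omega=dx^1\wedge\dots\wedge dx^n$, the measure
$m$ is a multiple of Lebesgue measure and $\dv U=\partial_iU^i$. Put
$Q(U)=\partial_{\bar j}U^i\,\overline{\partial_{\bar i}U^j}$. Then
\[
\partial_i\partial_{\bar j}\big(U^i\overline{U^j}\big)=Q(U)+|\dv U|^2+2\re\bar U(\dv U).
\]
If $U$ is smooth on the support of $\chi$, integration by parts gives
\begin{equation}\label{Boch}
\int\chi\big(Q(U)-|\dv U|^2\big)dm
=\int\chi_{U\bar U}\,dm+2\re\int U\chi\,\overline{\dv U}\,dm .
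\end{equation}
The identity $\chi_{X_b\bar V}=\bar V(X_b\chi)-(\nabla_{\bar V}X_b)\chi$ shows
that, for such a field $V$,
\begin{equation}\label{mixed}
\int\chi_{X_b\bar V}\,dm
=-\int X_b\chi\,\overline{\dv V}\,dm-\int(\nabla_{\bar V}X_b)\chi\,dm .
\end{equation}
Here the support of $\chi$ may meet the critical set, because $X_b\chi$ is
smooth. Define
\[
I_b=-\int\chi_{X_b\bar X_b}\,dm-2\re\int(\nabla_{\bar X_b}X_b)\chi\,dm .
\]
We claim that
\begin{equation}\label{claim}
\sum_bI_b=\int\chi_1(t)\,\mu(t)\,dt,\qquad
\mu(t):=-\sum_b\int_{Y_t}\chi_2\,\xi_b\wedge\bar\xi_b .
\end{equation}

Suppose first that the support of $\chi_1$ misses $\Sigma$. By \eqref{Boch} and
\eqref{mixed} with $U=V=X_b$,
\[
I_b=\int\chi\big(Q(X_b)-|\dv X_b|^2\big)dm .
\]
Choose local coordinates $(t,x^1,x^2)$ with $t=z$ and
$\Omega_t=dx^1\wedge dx^2$. Then
$X_b=\partial_{t_b}+X^1\partial_1+X^2\partial_2$, and on the fibre
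$\xi_b=d(X^1dx^2-X^2dx^1)$. The $(2,0)$-part of $\xi_b$ is $(\dv X_b)\Omega_t$.
Its $(1,1)$-part is $\db X^1\wedge dx^2-\db X^2\wedge dx^1$, and the wedge
product of this part with its conjugate is
$-Q(X_b)\,\Omega_t\wedge\bar\Omega_t$. Hence
\[
\xi_b\wedge\bar\xi_b=\big(|\dv X_b|^2-Q(X_b)\big)\,\Omega_t\wedge\bar\Omega_t ,
\]
and \eqref{claim} follows in this case.

It remains to show that the distribution $\chi_1\mapsto\sum_bI_b$ has no part
carried by $\Sigma$. Let $W(t)=\int_{Y_t}\chi_2\,\Omega_t\wedge\bar\Omega_t$. The
terms of $I_b$ which contain a derivative of $\chi_2$ are supported in the
collar, where $z$ is a proper submersion. So our distribution is
$-\frac14\Delta W$ plus a smooth function on the base. Off $\Sigma$ it equals
$\mu$. By \eqref{coh}, $\mu$ is bounded below near each point of the base, and by
\eqref{size}, $W$ is bounded. Locally, therefore, $-W+A|t|^2$ is bounded and
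subharmonic off $\Sigma$ for some constant $A$. It extends to a bounded
subharmonic function, and the Riesz measure of such a function does not charge
the polar set $\Sigma$. This proves \eqref{claim} in general.

Now drop the index $b$. Since $E=X-Z$,
\[
\chi_{Z\bar Z}=\chi_{E\bar E}-\chi_{X\bar X}+2\re\chi_{X\bar Z}.
\]
Insert this in \eqref{Boch} with $U=Z$, and use \eqref{mixed} with $V=Z$. We get
\[
\int\chi\big(Q(Z)-|\dv Z|^2\big)dm
=I+\int\Big(\chi_{E\bar E}+2\re(\nabla_{\bar E}X)\chi
-2\re E\chi\,\overline{\dv Z}\Big)dm .
\]
Finally $Q(Z)=|\db Z|^2$, because $Z$ is a gradient field and the Hessian is
symmetric. Summing over $b$ and using \eqref{claim} gives \eqref{formula}.
\end{proof}

The last line of \eqref{formula} is quadratic in $G-\bar G$, $\Hess z$ and
$\nabla\psi$. This yields a reverse H\"older inequality for $\Hess z$, up to a
period term. Put
\[
D(y,s)=\fint_{B(y,s)}|\Hess z|^2,\qquad
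\Pi(y,a)=a^{-N}\int_{|t-z(y)|<2a}\ \sum_{\alpha\in R_t(T(y,a))}|\partial\zeta_\alpha|^2\,dt .
\]

\begin{corollary}\label{cor-RH}
For every tube $T(y,a)$ with $B(y,3a)\subset T_0$,
\begin{equation}\label{RH}
D(y,a)\lesssim\Pi(y,a)+1+a^{-N}\int_{\mathcal C}|\Hess z|^2
+\Big(\fint_{B(y,3a)}|\Hess z|^q\Big)^{2/q},
\end{equation}
with a constant depending only on $n,K,v$.
\end{corollary}

\begin{proof}
Take a standard cut-off function $\chi_1$ at the scale $a$, equal to $1$ on
$\{|t-z(y)|\le3a/2\}$. The left side of \eqref{formula} is then
$\gtrsim a^ND(y,a)$.

Since $z$ is harmonic, $\dv Z_b=Z_b\psi=O(1)$. Everywhere on the tube we have
$|E_bz_c|\lesssim|G-\bar G|$ and $|\nabla G|\lesssim|\Hess z|$. On the collar,
\[
|E_b|\lesssim|G-\bar G|,\qquad|\db X_b|\lesssim|\Hess z|,\qquad
|\xi_b|\lesssim|\Hess z|+1 .
\]
By \eqref{coh}, \eqref{GM} and the Cauchy-Schwarz inequality, the right side of
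\eqref{formula} is therefore
\[
\lesssim a^N\Pi(y,a)+a^N+\int_{\mathcal C}|\Hess z|^2
+a^{-2}\int_{B(y,3a)}|G-\bar G|^2 .
\]
Now apply \eqref{SP} to $G$.
\end{proof}

\section{Hessian estimates for harmonic functions}\label{s3}

\subsection{Decay along a neck}

In the situation of Lemma \ref{lem-fib}, define for a function $u$ on $B(y,s)$
\[
\mathcal E(y,s)=s^{-2}\inf_\ell\sup_{B(y,s)}|u-\ell(z)|,
\]
where $\ell$ ranges over the real affine functions on $\C^k$.

\begin{lemma}\label{lem-decay}
There is $C_1=C_1(n,K,v)\ge1$ such that for every $\theta\in(0,1/10)$ there are
$\delta_2,C_2>0$ with the following property. If $y\in B(x_0,2)$, $s\le1$, and
$B(y,s)$ is a $\delta_2$-neck with nontrivial group, then
\begin{align}
D(y,\theta s)&\le C_1D(y,s)+C_2\big(\Pi(y,\theta s)+1\big),\label{decD}\\
\mathcal E(y,\theta s)&\le C_1\mathcal E(y,s)+C_2\sup_{B(y,s)}|\Delta u|.\label{decE}
\end{align}
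\end{lemma}

\begin{proof}
Suppose that \eqref{decD} fails, with $C_1$ to be determined, for a sequence of
$1/i$-necks and $C_2=i$. Write $D_i=D(y_i,s_i)$. Since
$D(y_i,\theta s_i)\lesssim\theta^{-N}D_i$, we have
$(\Pi(y_i,\theta s_i)+1)/D_i\to0$. Rescale the balls to unit size, so that they
converge to $B(0,1)\subset\Cone_\Gamma$. Let $A_i$ be $\Hess z$, normalized to
have mean square $1$. In the rescaled metric the normalizing factor is
$s_iD_i^{1/2}$, and $|\Ric|\le Ks_i^2$.

Commuting derivatives and using the Bianchi identity gives, for harmonic $z$,
\[
\Delta\Hess z=\Rm*\Hess z+\nabla(\Ric*\nabla z).
\]
After normalization the last term is the derivative of a tensor which tends to
zero uniformly. By (A) and elliptic estimates, $A_i$ subconverges locally
uniformly on the regular part. There $\Rm$ tends weakly to zero in every $L^m$,
so the limit $A$ is harmonic for the flat metric.

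The components of the lift of $A$ to $\C^n$ are harmonic off a linear subspace of
real codimension four, and they lie in $L^2$. Such a subspace has zero
$W^{2,2}$-capacity, so the singularity is removable. Hence $|A|\lesssim1$ on
$B(0,1/2)$. As $q<2$ and volumes converge, the $L^q$ norms of the $A_i$ on
$B(y_i,3\theta)$ converge to that of $A$ on $B(0,3\theta)$. The $L^2$ norms on
the collars converge as well. So \eqref{RH} with $a=\theta s_i$ gives
$\limsup D(y_i,\theta s_i)/D_i\le C(n,K,v)$. This is a contradiction if $C_1$ is
large.

Suppose that \eqref{decE} fails in the same way. Rescale to unit size, choose an
optimal $\ell_i$, and put $h_i=(u_i-\ell_i(z))/\mathcal E(y_i,1)$. Then
$|h_i|\le1$ and $\Delta h_i\to0$ uniformly. By \eqref{grad}, a subsequence
converges locally uniformly. The limit lifts to a $\Gamma$-invariant harmonic
function $h$ on the unit ball of $\C^n$, with $|h|\le1$. The group $\Gamma$ is
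nontrivial and acts freely on $S^3$, so the linear part of $h$ at $0$ depends
only on $w'$. Thus $|h-\ell(w')|\le C(n)|w|^2$ on $B(0,1/2)$ for some affine
$\ell$. Since $z-z(y_i)\to w'$, this is again a contradiction for large $C_1$.
\end{proof}

\subsection{Construction of the covering}

Call a smooth function $u$ on $B(x,2r)$ \emph{admissible} if $|\nabla u|\le1$ and
$|\Delta u|\le1/r$. Call $B(y,s)$ \emph{$\eta$-split} if it is within
Gromov-Hausdorff distance $\eta s$ of a ball of radius $s$ in a product
$\R^{N-4}\times S$, for some metric space $S$.

Fix $2<p<6$ and $\eta>0$, and put $\kappa=\min\{1/2,(6-p)/4\}$. Fix
$\theta\in(0,1/10)$ so small that
\begin{equation}\label{theta}
C_1\le\theta^{-\kappa},\qquad c_0\,\theta^{6-p}\le1/4 .
\end{equation}
Here $c_0=c_0(n)$ is a constant such that, for $j\le N-6$ and $\theta<1$, a ball
of radius $3$ in $\R^j$ can be covered by $c_0\theta^{6-N}$ balls of radius
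$\theta/4$.

\begin{proposition}\label{prop-cover}
There is $\delta>0$ with the following property. Let $r\le\delta$, and suppose
that $(x_0,r)$ is $\delta$-close to some $\Cone_\Gamma$ for some
$x_0\in B(x,r)$. Then $B(x,r)$ is covered by a set $\mathcal G$ and by balls
$B(y_i,s_i)$, with $y_i\in B(x,r)$ and $s_i\in\{\theta r,\theta^2r,\dots\}$, such
that
\begin{enumerate}[\rm(a)]
\item $\sum_is_i^{N-p}\le r^{N-p}/4$;
\item $\int_{\mathcal G}|\Hess u|^p\lesssim r^{N-p}$ for every admissible $u$ on
$B(x,2r)$;
\item $B(y,s)$ is $\eta$-split for all $y\in\mathcal G$ and $s\le\theta^2r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Rescale so that $r=1$ and apply Lemma \ref{lem-fib}. Let $\delta_2$ be given by
Lemma \ref{lem-decay}. We shall choose $\delta_1$, then $\delta'$, and then
$\delta\le\delta_1$. No constant below depends on $\delta'$ or $\delta$. By a
\emph{scale} we mean one of the numbers $\theta,\theta^2,\dots$

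\emph{Step 1: the stopping scale.} For $y\in B(x,1)$ let $\sigma(y)$ be the
largest scale $s$ such that
\[
r_h(y)\ge4s\qquad\text{or}\qquad s^2D(y,s)>\delta_1s^\kappa .
\]
Call $y$ \emph{stopped} if the second inequality holds at $s=\sigma(y)$, and
\emph{regular} otherwise.

If $s>\sigma(y)$ is a scale, the Poincar\'e inequality bounds the mean
oscillation of $G$ on $B(y,s)$ by $C\delta_1^{1/2}s^{\kappa/2}$. These bounds are
summable over the scales. At the scale $\theta$, the matrix $G$ is close to $I$
on average by Lemma \ref{lem-fib}(a). Hence, for $\delta'$ small,
\begin{equation}\label{GI}
\fint_{B(y,s)}|G-I|\le C(\theta)\,\delta_1^{1/2}
\qquad\text{for all scales }s\ge\sigma(y).
\end{equation}

\emph{Step 2: iteration.} We claim that if $\delta_1$ is small, $s>\sigma(y)$ is
a scale and $(y,s)$ is $\delta_1$-conical, then $B(y,s)$ is a $\delta_2$-neck
with nontrivial group.

To see this, take a sequence with $\delta_1\to0$ and rescale by $1/s$. The limit
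is a cone with vertex $y$. By \eqref{GI} and the definition of $\sigma$, the
limit of $z-z(y)$ has vanishing Hessian on the regular part, and $G=I$ there. It
is thus linear along rays, and it is the projection to an isometric factor
$\C^k$ \cite{CC96}. By (D) the cone is some $\Cone_\Gamma$. By (A) the group is
nontrivial, because $r_h(y)<4s$. This proves the claim.

By (C), only boundedly many scales fail to be $\delta_1$-conical at $y$. At each
of them we use the trivial bounds $D(y,\theta s)\lesssim D(y,s)$ and
$\mathcal E(y,\theta s)\lesssim\mathcal E(y,s)$. At all other scales
$s>\sigma(y)$ we use Lemma \ref{lem-decay} and \eqref{theta}. We start from
$D(y,\theta)+\mathcal E(y,\theta)\lesssim1$. For $s=\sigma(y)$ and admissible $u$
this gives
\begin{equation}\label{iter}
D(y,s)\lesssim s^{-\kappa}+\sum_{a\ge s}(a/s)^\kappa\,\Pi(y,a),
\qquad\mathcal E(y,s)\lesssim s^{-\kappa}.
\end{equation}
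The sum runs over the scales $a\le\theta^2$ for which $(y,a/\theta)$ is
$\delta_1$-conical. For the other scales we put $\Pi(y,a)=0$.

\emph{Step 3: summation of the periods.} For each scale $s$ choose a maximal
$s/2$-separated set of regular points with $\sigma=s$, and a maximal
$s/2$-separated set of stopped points with $\sigma=s$. Let $\mathcal Y_s$ be their
union. If $s<\theta$, then $r_h<4s/\theta$ on $\mathcal Y_s$. By (B) and the
Lipschitz continuity of $r_h$,
\begin{equation}\label{count}
\#\big(\mathcal Y_s\cap B(y,6a)\big)\lesssim(a/s)^{N-4+\kappa},
\qquad s\le a\le1 .
\end{equation}
For $s=\theta$ this bound is trivial.

Fix scales $a\ge s$, a point $t\notin\Sigma$ and a root $\alpha\in R_t(T_0)$.
Suppose that $\alpha$ belongs to both $R_t(T(y,a))$ and $R_t(T(y',a))$. Then the
two tubes intersect, since $\alpha\cdot\alpha\ne0$, and so $y'\in B(y,6a)$. Thus
\eqref{count} bounds the number of $y\in\mathcal Y_s$ for which the pair
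$(t,\alpha)$ contributes to $\Pi(y,a)$. For every pair that contributes we have
$|t|<4$, and $|\zeta_\alpha(t)|\lesssim a^2$ by \eqref{size}. Therefore
\eqref{area} gives
\[
\sum_{y\in\mathcal Y_s}s^N\Pi(y,a)
\lesssim(s/a)^N\,(a/s)^{N-4+\kappa}\,a^{4-\kappa}=s^{4-\kappa}.
\]
By \eqref{count} we also have $s^N\#\mathcal Y_s\lesssim s^{4-\kappa}$. Inserting
both bounds in \eqref{iter}, we obtain the key estimate
\begin{equation}\label{key}
\sum_{y\in\mathcal Y_s}s^ND(y,s)\lesssim s^{4-2\kappa}.
\end{equation}

\emph{Step 4: conclusion.} Let the balls $B(y_i,s_i)$ be the balls $B(y,s)$ with
$y\in\mathcal Y_s$ stopped. Let $\mathcal G$ be the union of the balls $B(y,s/2)$
with $y\in\mathcal Y_s$ regular. Together they cover $B(x,1)$.

A stopped point of $\mathcal Y_s$ has $D(y,s)>\delta_1s^{\kappa-2}$. By
\eqref{key}, the balls of radius $s$ contribute
$\lesssim s^{6-p-3\kappa}\le s^\kappa$ to the sum in (a). Lemma
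\ref{lem-fib}(a) gives $D(y,s)\lesssim\delta's^{-N}$, so stopped points occur only
at scales with $s^{N-2+\kappa}\lesssim\delta'$. Hence (a) holds if $\delta'$ is
small.

Let $y\in\mathcal Y_s$ be regular, so that $r_h(y)\ge4s$. Let $\ell$ be optimal
for $\mathcal E(y,s)$. By \eqref{iter}, the oscillation of $\ell(z)$ on $B(y,s)$
is $\lesssim s$. Hence $|\nabla\ell(z)|\lesssim1$ on $B(y,s/2)$, and \eqref{GI}
shows that $|\nabla\ell|\lesssim1$. Interior estimates in harmonic coordinates
give
\[
\fint_{B(y,s/2)}|\Hess(u-\ell(z))|^p\lesssim s^{-\kappa p},
\qquad\sup_{B(y,s/2)}|\Hess z|\lesssim s^{-1}.
\]
Consequently
\[
\int_{B(y,s/2)}|\Hess u|^p\lesssim s^{N-\kappa p}+s^{2-p}\,s^ND(y,s).
\]
Summing with \eqref{count} and \eqref{key}, we find
\[
\int_{\mathcal G}|\Hess u|^p
\lesssim\sum_s\big(s^{4-\kappa-\kappa p}+s^{6-p-2\kappa}\big)\lesssim1 ,
\]
which is (b).

For (c), let $y$ be regular, $y'\in B(y,\sigma(y)/2)$ and $s\le\theta^2$. Choose
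$\Lambda=\Lambda(n,\eta)$ large. If $s\le\sigma(y)/\Lambda$, then $B(y',s)$ is
$\eta s$-close to a Euclidean ball. Otherwise $B(y',2s)\subset B(y,s')$ for some
scale $s'$ with $\sigma(y)\le s'\le C(\theta,\Lambda)s$. By \eqref{GI} and the
definition of $\sigma$, the average of $|G-I|+s^2|\Hess z|^2$ over $B(y',2s)$ is
then at most $C(\theta,\Lambda)\delta_1^{1/2}$. For $\delta_1$ small, the almost
splitting theorem (\cite{CC96}, see \cite[Section 1]{CN15}) shows that $B(y',s)$
is $\eta$-split.
\end{proof}

\subsection{The local estimate}

\begin{theorem}\label{th-local}
For every $1\le p<6$, estimate \eqref{local} holds for all smooth functions $u$
on $B(x,2r)$, with $C=C(n,K,v,p)$.
\end{theorem}

\begin{proof}
We may assume $p>2$. Let $\theta$ and $\delta$ be as above. There is
$\eps\in(0,\delta]$ such that for $r\le\eps$ the set
\[
S=\{y\in B(x,r)\colon(y,r)\text{ is $\eps$-conical}\}
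\]
has one of the following two properties.
\begin{enumerate}[(1)]
\item For some $x_0\in S$, the pair $(x_0,r)$ is $\delta$-close to some
$\Cone_\Gamma$.
\item $S$ is covered by $c_0\theta^{6-N}$ balls of radius $\theta r$ centred in
$S$.
\end{enumerate}
Indeed, take a sequence with $\eps\to0$ and $S\neq\emptyset$, and rescale by
$1/r$. The limit is a cone, and all limit points of the sets $S$ are vertices. By
(D), either (1) or (2) holds for all large indices along a subsequence.

From now on, radii are powers of $\theta$ not exceeding $\eps$. Fix $\tau>0$. Let
$U_j(r)$ be the set of points $y$ with $r_h(y)\ge\tau$ for which $(y,s)$ fails to
be $\eps$-conical for at most $j$ radii $s\le r$. Put $\mathcal K_{-1}=0$ and
\[
\mathcal K_j=\sup\ r^{p-N}\int_{B(x,r)\cap U_j(r)}|\Hess u|^p,
\]
where the supremum is over all $x$, all radii $r$ and all admissible $u$ on
$B(x,2r)$. Interior estimates show that $\mathcal K_j\lesssim1+\tau^{-p}<\infty$.
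If $y\in B(x,r)$ and $s\le\theta r$, then $u$ is admissible on $B(y,2s)$, and
$U_j(r)\subset U_j(s)$.

We split $B(x,r)\cap U_j(r)$ into two parts. The points outside $S$ lie in
$U_{j-1}(\theta r)$. Covering them by $C\theta^{-N}$ balls of radius $\theta r$,
we see that they contribute at most $C\mathcal K_{j-1}r^{N-p}$ to the integral.
In case (1), the points of $S$ contribute at most $(C+\mathcal K_j/4)r^{N-p}$, by
Proposition \ref{prop-cover}(a) and (b). In case (2) they contribute at most
$c_0\theta^{6-p}\mathcal K_jr^{N-p}\le\mathcal K_jr^{N-p}/4$. Therefore
\[
\mathcal K_j\le C\mathcal K_{j-1}+C+\mathcal K_j/4 .
\]
By induction, $\mathcal K_j\le C(j)$ with a bound independent of $\tau$. By (C)
there is $j\lesssim1$ such that $U_j(r)=\{r_h\ge\tau\}$ for all $r$. Letting
$\tau\to0$ gives
\[
\int_{B(x,r)}|\Hess u|^p\lesssim r^{N-p}
\]
for admissible $u$. For general $r\le1$, cover $B(x,r)$ by boundedly many balls
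whose radius is a power of $\theta$, comparable to $r$ and at most
$\min\{\eps,r/10\}$. On each of them, normalize $u$ by means of \eqref{grad}.
\end{proof}

\begin{theorem}\label{th-split}
For every $p<6$ and $\eta>0$ there is $C=C(n,K,v,p,\eta)$ such that
\[
\Vol\{y\in B(x,1)\colon B(y,s)\text{ is not $\eta$-split}\}\le Cs^p,
\qquad x\in M,\quad0<s\le1 .
\]
\end{theorem}

\begin{proof}
Fix $s$. Repeat the preceding proof with $|\Hess u|^p$ replaced by $s^{-p}$ times
the indicator function of the set of $y$ for which $B(y,s)$ is not $\eta$-split.
The numbers $\mathcal K_j$ are again finite. Radii $r<s/\theta^2$ contribute at
most a constant to the supremum. For $r\ge s/\theta^2$, use Proposition
\ref{prop-cover}(c) in place of (b).
\end{proof}

\section{Hessian estimates for the heat semigroup}\label{s4}

Let $d$ be the Riemannian distance. For a suitable constant $c>0$ and $t\le1$ put
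\[
H_tf(x)=t^{-n}\int_Me^{-c\,d(x,y)^2/t}|f(y)|\,dy .
\]
The Gaussian bounds for the heat kernel and its time derivatives
\cite{LY,Davies} give
\begin{equation}\label{gauss}
\sup_{B(x,10\sqrt t)}t^j|\Delta^jP_tf|\lesssim H_tf(x),\qquad j=0,1,2 .
\end{equation}
The operators $H_t$ are uniformly bounded on $L^p$ for $1\le p\le\infty$. The
maximal operators $H^*f=\sup_{t\le1}H_tf$ and
$\mathcal Mf(x)=\sup_{r\le2}\fint_{B(x,r)}|f|$ are bounded on $L^p$ for $p>1$.

\begin{theorem}\label{th-semi}
For every $1\le p<6$, estimate \eqref{semi} holds with $C=C(n,K,v,p)$.
\end{theorem}

\begin{proof}
For $t\le1$, Theorem \ref{th-local} and \eqref{gauss} give
\[
\fint_{B(x,\sqrt t)}|\Hess P_tf|^p\lesssim t^{-p}\,H_tf(x)^p .
\]
Integrate over $x\in M$. For $t>1$ write $P_t=P_1P_{t-1}$.
\end{proof}

To pass to \eqref{CZ} we have to sum over all time scales, and for this we need
some smoothness of $\Hess P_tf$. For a tensor field $A$ let
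\[
\osc_rA(x)=\fint_{B(x,r)}\fint_{B(x,r)}|A(y)-/\!/A(y')|\,dy\,dy',
\]
where $/\!/$ is parallel transport along the minimal geodesic from $y'$ to $y$.
This geodesic is unique for almost all pairs. The quantity $\osc_r$ is
subadditive in $A$, and it dominates the mean oscillation of $|A|$. By the
triangle inequality and the segment inequality,
\begin{equation}\label{osc}
\osc_rA(x)\le2\fint_{B(x,r)}|A|,\qquad
\osc_rA(x)\lesssim r\fint_{B(x,2r)}|\nabla A| .
\end{equation}

\begin{lemma}\label{lem-osc}
For $1<p<6$ there is $\gamma>0$ such that
\[
\|\osc_r\Hess P_tf\|_p\lesssim t^{-1}(r^2/t)^\gamma\|f\|_p,
\qquad 0<r\le1,\quad0<t\le1 .
\]
\end{lemma}

\begin{proof}
Let $h=P_tf$ and $\rho_y=\min\{r_h(y),\sqrt t\}/10$. In harmonic coordinates
about $y$ we have $g^{ij}\partial_i\partial_jh=\Delta h$. Differentiate this
equation and use the $W^{2,m}$ bounds on the metric. For $y\in B(x,2\sqrt t)$
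this gives
\[
\fint_{B(y,\rho_y)}|\nabla\Hess h|
\lesssim\sup_{B(y,2\rho_y)}\big(\rho_y^{-2}|\nabla h|+|\nabla\Delta h|\big)
\lesssim\rho_y^{-2}\,t^{-1/2}H_tf(x),
\]
by \eqref{grad} and \eqref{gauss}. By (B),
$\fint_{B(x,2\sqrt t)}\rho_y^{-2}\,dy\lesssim t^{-1}$. Integrating in $y$ and then
in $x$, we get $\|\nabla\Hess P_tf\|_1\lesssim t^{-3/2}\|f\|_1$.

By \eqref{osc}, the sublinear operator $f\mapsto t\osc_r\Hess P_tf$ therefore has
norm $\lesssim r/\sqrt t$ on $L^1$. By \eqref{osc} and Theorem \ref{th-semi}, it
has norm $\lesssim1$ on $L^{p_1}$ for a fixed $p_1\in(p,6)$. The Marcinkiewicz
interpolation theorem finishes the proof.
\end{proof}

\begin{theorem}\label{th-CZ}
For every $1<p<6$, inequality \eqref{CZ} holds with $C=C(n,K,v,p)$.
\end{theorem}

\begin{proof}
For $p\le2$ this is known under a lower Ricci bound \cite{GP,CCT21}. Let $2<p<6$,
$u\in C_c^\infty(M)$ and $f=\Delta u$. Bochner's formula with a cut-off function
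gives, for smooth $h$ and $r\le1$,
\begin{equation}\label{L2}
\fint_{B(x,r)}|\Hess h|^2\lesssim\fint_{B(x,2r)}\big(|\Delta h|^2+r^{-4}|h|^2\big).
\end{equation}
Let $r_j=2^{-j}$. Apply the Fefferman-Stein inequality \cite{FS} to $|\Hess u|$
on each cube of a fixed small generation of a Christ decomposition \cite{Christ}.
This gives
\[
\|\Hess u\|_p\lesssim\Big\|\sup_{j\ge0}\osc_{r_j}\Hess u\Big\|_p
+\Big\|\fint_{B(\cdot,1)}|\Hess u|\Big\|_p .
\]
By \eqref{L2}, the last term is $\lesssim\|f\|_p+\|u\|_p$.

For $a\le1$ put $u_a=P_au-\frac a2P_af$, and let $f_t=\frac t4\Delta P_{t/2}f$.
Differentiating in $a$ shows that
\[
u_a=u_1+\int_a^1P_{t/2}f_t\,dt,\qquad
u-u_a=\frac a2P_af-\frac12\int_0^aP_tf\,dt .
\]
By \eqref{gauss}, $a^{-1}|u-u_a|+|\Delta(u-u_a)|\lesssim H^*f$. Take $a=r_j^2$,
use \eqref{osc} and \eqref{L2}, and substitute $t=\lambda r_j^2$. We obtain
\[
\osc_{r_j}\Hess u\lesssim\big(\mathcal M((H^*f)^2)\big)^{1/2}
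+\mathcal M(|\Hess u_1|)+\int_1^\infty g_{j,\lambda}\,\frac{d\lambda}\lambda .
\]
Here $g_{j,\lambda}=t\,\osc_{r_j}\Hess P_{t/2}f_t$ if $t=\lambda r_j^2\le1$, and
$g_{j,\lambda}=0$ otherwise.

The first two terms do not depend on $j$. They have $L^p$ norm
$\lesssim\|f\|_p+\|u\|_p$, because $p>2$ and by Theorem \ref{th-semi}. For the
third term, Lemma \ref{lem-osc} gives
\[
\Big\|\sup_jg_{j,\lambda}\Big\|_p^p\le\sum_j\|g_{j,\lambda}\|_p^p
\lesssim\lambda^{-\gamma p}\sum_{j\colon\lambda r_j^2\le1}\|f_{\lambda r_j^2}\|_p^p
\lesssim\lambda^{-\gamma p}\|f\|_p^p .
\]
The last inequality holds because the map $f\mapsto(f_{\lambda r_j^2})_j$ is
bounded from $L^2$ to $\ell^2(L^2)$ by the spectral theorem, and from $L^\infty$
to $\ell^\infty(L^\infty)$ by \eqref{gauss}, uniformly in $\lambda$. By
interpolation it is bounded from $L^p$ to $\ell^p(L^p)$. Since
$\lambda^{-\gamma-1}$ is integrable on $[1,\infty)$, the proof is complete.
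\end{proof}

\begin{corollary}\label{cor-global}
Let $1<p<6$. The inequality $\|\Hess u\|_p\le C\|\Delta u\|_p$ holds for all
$u\in C_c^\infty(M)$
\begin{enumerate}[\rm(a)]
\item with $C=C(n,p)$, if $M$ is a K\"ahler-Einstein Fano manifold;
\item with $C=C(n,v,p)$, if $M$ is complete, Ricci-flat and K\"ahler, $\omega$ is
exact, and $\Vol B(x,r)\ge vr^N$ for all $x$ and $r$.
\end{enumerate}
\end{corollary}

\begin{proof}
The inequality is scale invariant. In case (a), normalize $\Ric=g$, so that
$K_M^{-1}$ is a polarization. The volume is at least $(2\pi)^n/n!$, and the
diameter is bounded by Myers' theorem. So \eqref{H} holds with $v=v(n)$. For $u$
of mean zero, the Lichnerowicz spectral gap and interpolation give
$\|u\|_p\le C(n,p)\|\Delta u\|_p$. Now apply Theorem \ref{th-CZ}.

In case (b), every multiple $\eps^2\omega$ is exact, hence polarized, and it
satisfies \eqref{H} with $K=0$ and the same $v$. For this metric \eqref{CZ} reads
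$\|\Hess u\|_p\le C(\|\Delta u\|_p+\eps^2\|u\|_p)$ in terms of the original
metric. Let $\eps\to0$.
\end{proof}

\section{Sharpness of the exponent}\label{s5}

\begin{theorem}\label{th-sharp}
For every $n\ge3$ there are $v>0$ and a family of complete Ricci-flat polarized
K\"ahler metrics on $\C^n$ satisfying \eqref{H} with $K=0$ and this $v$, with the
following properties. For each $p\ge6$, no constant $C$ makes \eqref{CZ} hold on
the whole family. For each $p>6$ the same is true of \eqref{semi}, and of
\eqref{local} even for harmonic functions.
\end{theorem}

\begin{proof}
Let $g$ be the complete Calabi-Yau metric on $\C^3$ constructed by Li \cite{Li};
see also \cite{CR,Sz}. It has Euclidean volume growth. It is uniformly equivalent
to the explicit ansatz of \cite{Li}, and the distance estimate given there shows
that the harmonic function $h=\re(x_1^2+x_2^2+x_3^2)$ satisfies
$|h|\lesssim1+d(0,\cdot)$. By \eqref{grad} at large scales, which is valid since
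$\Ric=0$, the gradient of $h$ is bounded. The origin is a nondegenerate critical
point of $h$, so $\Hess h(0)\ne0$.

Let $g_\eps$, $0<\eps\le1$, be the product of $\eps^2g$ with flat $\C^{n-3}$.
These metrics have exact K\"ahler forms, and they satisfy \eqref{H} with $K=0$
and a fixed $v$.

The functions $\eps h$ are $g_\eps$-harmonic and uniformly bounded on the
$g_\eps$-ball $B(0,2)$. Their Hessians have size $\gtrsim\eps^{-1}$ on a subset of
$B(0,1)$ of volume $\gtrsim\eps^6$. Hence \eqref{local} fails for $p>6$.

Let $p\ge6$, and suppose that \eqref{CZ} holds uniformly in $\eps$. As in the
proof of Corollary \ref{cor-global}(b), we get $\|\Hess u\|_p\le C\|\Delta u\|_p$
for $g_1$. Multiply a test function on $\C^3$ by increasingly spread-out test
functions on $\C^{n-3}$. This gives the same inequality on $(\C^3,g)$.

Take cut-off functions $\phi_j$ as in \cite{CC96}, equal to $1$ on $B(0,2^j)$ and
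supported in $B(0,2^{j+1})$, with
$2^j|\nabla\phi_j|+4^j|\Delta\phi_j|\lesssim1$. Put
\[
u_J=\frac hJ\sum_{j=1}^J\phi_j .
\]
Then $u_J=h$ on $B(0,2)$, so $\|\Hess u_J\|_p$ is bounded below independently of
$J$. On the other hand, $\Delta u_J$ is supported in the annuli
$B(0,2^{j+1})\setminus B(0,2^j)$ with $1\le j\le J$, and
$|\Delta u_J|\lesssim2^{-j}/J$ on the $j$-th annulus. Thus
\[
\|\Delta u_J\|_p^p\lesssim J^{-p}\sum_{j=1}^J2^{j(6-p)}\le J^{1-p}\longrightarrow0,
\]
which is a contradiction.

Finally, suppose that \eqref{semi} holds uniformly for some $p_1>6$. By
interpolation with Theorem \ref{th-semi} it then holds for $p=6$. The proofs of
Lemma \ref{lem-osc} and Theorem \ref{th-CZ} now apply with $p=6$ and give
\eqref{CZ}, which we have just excluded.
\end{proof}

\end{document}
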